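# A Quadratic Bound for the Codimension of the Andreotti–Mayer Loci

Claude

*Autonomous unpublished manuscript*

## Introduction

The theta divisor of a principally polarized abelian variety $(X,\Theta)$ of dimension $g$ acquires singular points along a divisor in the moduli space $\mathcal A_g$. Non-isolated singularities are much rarer. The classical examples come from curves or from abelian varieties that are not simple. How rare they are is measured by the loci

$$N_{g,k}=\overline{\{[(X,\Theta)]\in\mathcal A_g:\ \dim \operatorname{Sing}(\Theta)=k\}},$$

which go back to Andreotti and Mayer [A-M]. We follow Ciliberto and van der Geer [C-G1] in asking for dimension exactly $k$ before taking the closure. These authors proved that $\operatorname{codim}N_{g,k}\ge k+2$ for $1\le k\le g-3$. They conjectured the bound $\binom{k+2}{2}$ for components with simple general member. Neither bound involves $g$.

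We show that for simple abelian varieties a single curve of singular points already imposes at least $\epsilon g^2$ conditions, where $\epsilon>0$ is an absolute constant. We then determine the exact codimension of $N_{g,k}$ in two ranges. In particular, for fixed $k$ and large $g$ it equals $k(g-k)+2^k$.

We work over $\mathbb C$. Subvarieties are algebraic, closed and irreducible.

## 1. Review of Earlier Results

By [A-M], the Jacobian locus is a component of $N_{g,g-4}$ and the hyperelliptic locus is a component of $N_{g,g-3}$. Debarre [D2] showed that the Prym locus is a component of $N_{g,g-6}$ for $g\ge7$. In [D1] he constructed components consisting of non-simple abelian varieties; related families were studied by Auffarth and Codogni [A-C]. Mumford [M2] proved that $\operatorname{codim}N_{g,k}\ge2$ for $k\ge1$, and this was improved as follows.

**(1.1) Theorem.** (Ciliberto–van der Geer [C-G1]) *For $1\le k\le g-3$ one has $\operatorname{codim}N_{g,k}\ge k+2$. If moreover $g\geq5$ and $k>g/3$, then $\operatorname{codim}N_{g,k}\ge k+3$.*

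In [C-G2] they restated their conjecture for components whose general member has endomorphism ring $\mathbb Z$. They proved it for $k=1$, including the description of the cases of equality, by degenerating to the boundary of $\mathcal A_g$. The corrected proof uses work of Grushevsky and Hulek [G-H].

## 2. The Bounds on the Codimension

**(2.1) Theorem.** *There is an absolute constant $\epsilon>0$ with the following property. If the very general member of a subvariety $N\subset\mathcal A_g$ is simple and has $\dim\operatorname{Sing}(\Theta)\ge1$, then $\operatorname{codim}N\ge\epsilon g^2$.*

Since $\dim\mathcal A_g=g(g+1)/2$, the order of growth is optimal. Without the simplicity hypothesis we have the following bound, which is always at least $k+2$.

**(2.2) Theorem.** *For $1\le k\le g-3$ we have*

$$\operatorname{codim}N_{g,k}\ \ge\ \min\left\{k(g-k),\ \frac{g^2-k^2}{4},\ \max\left(\binom{k+2}{2},\ \epsilon g^2\right)\right\}.$$

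At both ends of the range of $k$ we find the exact value.

**(2.3) Theorem.** *There is an absolute constant $C$ such that the following holds for $1\le k\le g-3$.*

*i) If $g\ge C\,2^k$, then $\operatorname{codim}N_{g,k}=k(g-k)+2^k$.*

*ii) If $g-k$ is even and $g\le\sqrt3\,(k+1)$, then $\operatorname{codim}N_{g,k}=(g^2-k^2)/4$.*

Thus $\operatorname{codim}N_{g,1}=g+1$ for large $g$. The Jacobians of genus $5$ show that some lower bound on $g$ is needed.

Our $\epsilon$ is very small, and we have not computed $\epsilon$ or $C$. We do not determine the codimension outside the two ranges of (2.3), nor the cases of equality in the conjecture of [C-G1]. The following also remains open.

**(2.4) Problem.** Is $\dim N=O(g)$ in the situation of Theorem (2.1)?

The proof of (2.1) has three parts. In Section 4 we show that a sufficiently generic family admits degenerations with prescribed data. In Section 5 we show that theta constants impose independent conditions on such families. In Sections 6 and 7 we design a degeneration in which a curve of singular points forces too many theta constants to vanish.

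Several ideas are borrowed.

- Hessians are used as conormal vectors in [A-M] and [C-G1].
- The Ax–Schanuel theorem is used to produce submersions in [A-C-Z] and [Ga1], and to produce non-simple fibres and boundary points in [G-M-S-T].
- Pairing with $\lambda_g\lambda_{g-1}$ is familiar from Faber's work on curves [F].
- The relation between singular points and linear dependences among leading monomials is the principle behind tropical discriminants [D-F-S].

## 3. Theta Series and the Heat Equation

Put $e(x)=\exp(2\pi ix)$ and $\Lambda_\tau=\mathbb Z^g+\tau\mathbb Z^g$. A *theta series* of genus $g$ and level $\ell$ is a function

$$f(\tau,z)=\sum_{m\in\ell^{-1}\mathbb Z^g}\gamma(m)\,e(\tfrac12m^t\tau m+m^tz)$$

on $\mathbb H_g\times\mathbb C^g$, where $\gamma$ is periodic modulo $\ell\mathbb Z^g$. It satisfies the heat equations. If $f\ne0$, then $f(\tau,\cdot)\neq0$ for every $\tau$.

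Write $m=(m',m'')\in\mathbb Q^{g-\rho}\times\mathbb Q^\rho$. We say that $f$ has *depth* $\le\rho$ if $\gamma$ vanishes for $m'\notin\mathbb Z^{g-\rho}$ and is otherwise independent of $m'$. Riemann's function $\theta$ has depth $0$.

The reflection $f(\tau,-z)$ is again a theta series. So is the translate

$$f[\alpha,\beta](\tau,z)=e(\tfrac12\alpha^t\tau\alpha+\alpha^t(z+\beta))\,f(\tau,z+\tau\alpha+\beta),\qquad \alpha,\beta\in\mathbb Q^g.$$

From now on $\mathcal A_g$ carries a sufficiently divisible level $\ell$, and $\mathcal X_g\to\mathcal A_g$ is the family with fibres $\mathbb C^g/\ell\Lambda_\tau$. The series under consideration are then sections of a relatively ample line bundle [I]. We raise the level when necessary, replacing subvarieties by components of their preimages.

We write $\mathcal X_g^n$ for the $n$-fold fibre power, $n\ge0$, and $\tilde Y$ for the preimage of $Y\subset\mathcal X_g^n$ in $\mathbb H_g\times\mathbb C^{gn}$. Singular points, multiplicities and Hessians refer to the variable $z$.

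**(3.1) Lemma.** *Let $f_1,\dots,f_R$ have level $\ell$, and let $x_1,\dots,x_R\in\mathbb Q^{2g}$ be such that the $2R$ points $\pm x_i$ are distinct modulo $\ell^{-1}\mathbb Z^{2g}$. If the even part of $\sum f_i[x_i]$ vanishes, then all $f_i$ vanish.*

*Proof.* The commuting operators $[\lambda]$, $\lambda\in\ell\mathbb Z^{2g}$, act on $f_i[x_i]$ and on its reflection by the characters $e(\pm\langle\lambda,x_i\rangle)$. These $2R$ characters are distinct. $\square$

Suppose that a solution $F$ of the heat equations is singular along a submanifold of $\mathbb H_g\times\mathbb C^g$, and let $Q$ be its Hessian. Differentiating $F=0$ along the submanifold gives

$$\operatorname{tr}(Q\,d\tau)=0.\tag{1}$$

So if a family of singular points dominates $M\subset\mathcal A_g$, then its Hessians over a general point of $M$ lie in the conormal space of $M$.

A point $(X,x_1,\dots,x_n)$ of $\mathcal X_g^n$ is *Hodge generic* if $X$ has Hodge group $\mathrm{Sp}_{2g}$ and the $x_j$ are linearly independent over $\mathbb Z$. A subvariety is Hodge generic if it contains such a point. Its very general point is then Hodge generic.

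**(3.2) Theorem.** (Ax–Schanuel; [M-P-T], [Ga1]) *Let $Y\subset\mathcal X_g^n$ be a subvariety, and let $\Pi$ be an affine subspace of $\mathbb H_g\times\mathbb C^{gn}$ that projects injectively to $\mathbb H_g$. A component of $\tilde Y\cap\Pi$ through a Hodge generic point has dimension at most $\max(0,\dim Y-\operatorname{codim}\Pi)$.*

Indeed, [Ga1, §3] treats all mixed Shimura varieties of Kuga type, and it places a component of excess dimension in a proper weakly special subvariety. By the description of these in [Ga2, §3], one that contains a Hodge generic point lies in a fibre over $\mathcal A_g$.

**(3.3) Proposition.** *Let $f\ne0$ be a theta series and let $M\subset\mathcal A_g$ be Hodge generic of codimension $\chi$.*

*i) If $\dim\operatorname{Sing}f(\tau,\cdot)\ge k\ge0$ along $M$, then $\chi\ge\binom{k+2}{2}$.*

*ii) If $f(\tau,\cdot)$ has a point of multiplicity $\ge3$ along $M$, then $\chi\ge g/2$.*

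*Proof.* Let $S\subset\mathcal X_g$ be a subvariety of singular points dominating $M$, with general fibre of dimension $k$. Let $\mu$ be the multiplicity at its general point. Choose a derivative $F$ of $f$ of order $\mu-2$ whose Hessian $Q$ on $S$ has generic rank $s>0$.

The function $F$ is singular along $S$. So (1) holds, and $\ker Q$ contains the tangent space to the fibre of $S\to M$. Hence $s\le g-k$. On a very general fibre the rational map $x\mapsto[Q_x]$ is generically finite. Otherwise a simple abelian variety would contain a curve with all its tangent lines in a fixed proper subspace.

Take a small open set $U\subset\tilde S$ on which $(\tau,x)\mapsto(\tau,[Q])$ is injective and $Q=PP^t$, with $P$ a holomorphic $g\times s$ matrix. Consider the map

$$U\times\mathbb C^*\times \mathrm O(s)\longrightarrow\mathbb C^{2gs},\qquad(\tau,x,\lambda,o)\mapsto(P',R')=(\lambda Po,\ \lambda\tau Po).$$

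The form $\operatorname{tr}(P'^tdR'-R'^tdP')$ pulls back to $\lambda^2\operatorname{tr}(Q\,d\tau)=0$. So the differential has isotropic image and rank at most $gs$.

Each fibre of the map projects with finite fibres to $\tilde M\cap\{\tau:\tau P'=R'\}$. The affine space appearing here has codimension $d=gs-\binom s2$, and the intersection has dimension at least $\dim M-d+k+1$. Applying (3.2) at a Hodge generic $\tau$, we see that this number is at most $0$. This means that

$$\chi\ge\binom{g-s+1}{2}+k+1,\tag{2}$$

and i) follows.

If $\mu\ge3$, take a derivative of order $\mu-3$ with non-zero cubic term. By (1) the first polars of this cubic span a space of dimension at most $\chi$, so the cubic depends on at most $\chi$ linear forms. We may therefore choose $F$ with $s\le\chi$. Then (2) gives $\chi\ge g-\chi$. $\square$

## 4. Degenerations of Hodge Generic Subvarieties

Let $\lambda_i$ be the Chern classes of the Hodge bundle on a smooth projective toroidal compactification of $\mathcal A_g$, $g\ge2$.

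**(4.1) Lemma.** *Let $M\subset\mathcal A_g$ be a subvariety of dimension $d\ge2g-1$. Then $\lambda_g\lambda_{g-1}\lambda_1^{d-2g+1}\cdot\overline M\ge0$, and the following are equivalent:*

*a) $M$ is Hodge generic;*

*b) for some $g\times2$ matrix $P$, the map $\tau\mapsto\tau P$ has rank $2g-1$ at some smooth point of $\tilde M$;*

*c) $\lambda_g\lambda_{g-1}\lambda_1^{d-2g+1}\cdot\overline M>0$.*

*Proof.* The intersection number is the integral over $M$ of the Chern forms of the Hodge metric ([M1], [K, §5]). At a point of $\mathbb H_g$ these forms agree with the invariant Chern forms of the dual tautological bundle on the Lagrangian Grassmannian.

On the Grassmannian, $c_gc_{g-1}$ is the class of the variety of Lagrangians containing a given isotropic plane. Averaging this variety over the compact group shows that $c_g\wedge c_{g-1}$ is a positive average, over all $P$ of rank $2$, of the volume forms pulled back by $\tau\mapsto\tau P$. Since $c_1$ is a Kähler form, we obtain the inequality and the equivalence of b) and c).

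Theorem (3.2), applied to the fibres of $\tau\mapsto\tau P$, shows that a) implies b).

Assume b), and let $G$ be the Hodge group of a very general point of the relevant component of $\tilde M$. Put $H=\mathbb C^{2g}$ and $F_\tau=\{(v,-\tau v)\}\subset H$. The Hodge cocharacter acts on $F_\tau$ by homotheties. So every homogeneous $G$-invariant polynomial of positive degree on $H\oplus H$ vanishes on all the spaces $F_\tau\oplus F_\tau$.

By b) the union of these spaces has dimension $4g-1$. It is therefore Zariski dense in the irreducible quadric $\langle v_1,v_2\rangle=0$. It follows that the invariants of bidegree $(2,2)$ are the multiples of $\langle v_1,v_2\rangle^2$. As $G$ is reductive, $\operatorname{Sym}^2H\cong\mathfrak{sp}_{2g}$ is an irreducible $G$-module. It contains the Lie algebra of $G$, so $G=\mathrm{Sp}_{2g}$. $\square$

**(4.2) Corollary.** *Let $B$ be a smooth complete curve and let $Y\subset B\times\mathcal A_g$ be a subvariety dominating $B$, of relative dimension $d\ge2g-1$. If one fibre has a Hodge generic component, then every fibre has one.*

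*Proof.* The degree of $\lambda_g\lambda_{g-1}\lambda_1^{d-2g+1}$ is the same on all fibres of $\overline Y\to B$. Components in the boundary contribute nothing, because $\lambda_g$ vanishes on the boundary [C-M-O-P, Theorem 3]. Now apply (4.1). $\square$

Let $g=r+h$ with $r\ge0$ and $h\ge2$. On $\mathbb H_g\times\mathbb C^{gn}$ write

$$\tau=\begin{pmatrix}t&b^t\\ b&\tau'\end{pmatrix},\qquad z_j=(w_j,y_j),\qquad b=\tau'\alpha+\beta,\qquad y_j=\tau'\alpha_j+\beta_j,$$

with $\tau'\in\mathbb H_h$ and $\alpha,\beta,\alpha_j,\beta_j$ real. We call the latter the *real coordinates*. Put $t^*=t-\alpha^t\tau'\alpha\in\mathbb H_r$ and $w_j^*=w_j-\alpha^ty_j$.

**(4.3) Proposition.** *Let $Y\subset\mathcal X_g^n$ be Hodge generic of codimension $\chi\le\binom{h-1}{2}$, and let $Y^\circ\subset Y$ be dense and Zariski open. There is a non-empty open set $\mathcal U$ of real coordinates with the following property.*

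*Fix a rational point of $\mathcal U$, and a function $\varphi$ on $\mathbb Z^r$ that is the sum of a positive definite rational quadratic form and a rational linear form. Then there is a Hodge generic $M\subset\mathcal A_h$ of codimension $\chi$ such that each $\tau_0'\in\tilde M$ is reached by a branch at infinity of an algebraic curve in $Y^\circ$. Along this branch the real coordinates have the given values, $\tau'\to\tau'_0$, and*

$$\tfrac12m^tt^*m+m^tw_j^*=\zeta\varphi(m)+\varphi_j(m)\qquad(j=1,\dots,n),$$

*where $\operatorname{Im}\zeta\to\infty$ and the polynomials $\varphi_j$ converge.*

For $r=0$ the conclusion means that the given torsion points lie in $Y$ over $M$.

*Proof.* Fix an $h\times2$ matrix $P$ of rank $2$. Let $\Psi$ be the real analytic map given by the real coordinates, $t^*$, the $w_j^*$ and $\tau'P$. Its fibres are complex affine spaces of dimension $\binom{h-1}{2}$, and they project injectively to $\mathbb H_g$.

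Take a smooth Hodge generic point of $\tilde Y^\circ$ at which $\Psi|_{\tilde Y}$ has maximal rank. By (3.2) the fibre through it has the expected dimension, so $\Psi|_{\tilde Y}$ is a submersion there. Let $\mathcal U$ be a small neighbourhood of its real coordinates.

For rational values of the real coordinates, the map $(t^*,w^*_j,\tau')\mapsto(\tau,z_j)$ is a product embedding followed by a rational symplectic transformation. At a suitable level it induces a morphism $\mathcal X_r^n\times\mathcal A_h\to\mathcal X_g^n$. The preimage of $Y$ has a component $Y_1$ that meets the preimage of $Y^\circ$ and dominates $\mathcal X_r^n$. Its general fibre has codimension $\chi$ in $\mathcal A_h$ and has a Hodge generic component, by (4.1). This settles the case $r=0$.

For $r>0$, take a toroidal compactification of $\mathcal X_r^n$ with a boundary divisor corresponding to the ray of $\varphi$ ([F-C, Ch. VI]). Let $B$ be a general complete curve transversal to this divisor. Restrict $Y_1$ to the generic point of $B$ and take the closure in $B\times\mathcal A_h$.

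By (4.2), the fibre over the boundary point has a Hodge generic component $M$. Through each point of $M$ we can draw a curve in this closure that dominates $B$ and maps generically to $Y^\circ$. $\square$

## 5. Triple Points and Theta Constants

Put $d_g=(g-5)^2/6$. For a subvariety $T\subset\mathcal X_g$ put $\operatorname{def}T=\dim\mathcal A_g-\dim T$.

**(5.1) Theorem.** *Let $g\ge7$ and let $f\ne0$ be a theta series of multiplicity $\ge3$ along a subvariety $T\subset\mathcal X_g$. Assume that either*

*a) $T$ is Hodge generic, or*

*b) $f$ is even and $T$ is the zero section over a Hodge generic subvariety of $\mathcal A_g$.*

*Then $\operatorname{def}T\ge d_g$.*

*Proof.* By (3.3) we have $\operatorname{def}T\ge1$, which settles $g=7$. Let $g\ge8$ and suppose $\operatorname{def}T<d_g$. View $T$ as a Hodge generic subvariety of $\mathcal X_g^n$, with $n=1$ in case a) and $n=0$ in case b). Its codimension is at most $\binom{g-2}{2}$.

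In the coordinates of Section 4 with $r=1$, we expand

$$f=\sum_{p\in\ell^{-1}\mathbb Z}e(\tfrac12p^2t+pw)\,f^{(p)}(\tau',y+pb).$$

The $f^{(p)}$ are theta series of genus $g-1$ and depend periodically on $p$.

In case a), choose an irrational number $a_0$. Among the $p$ with $f^{(p)}\ne0$, let $p_0$ and $p_1$ give the smallest and the second smallest value of $p^2/2+pa_0$. Take a smooth toroidal compactification of $\mathcal X_g$ having a two-dimensional cone in the $(\operatorname{Im}t,\operatorname{Im}w)$-plane so close to the slope $a_0$ that $p_0$ and $p_1$ keep this property, strictly, on the closed cone.

Let $\Sigma$ be the stratum of this cone. In case b), let $\Sigma$ be the boundary stratum $\operatorname{Im}t=\infty$ of $\mathcal A_g$. In both cases $\Sigma$ is $\mathcal X_{g-1}^{n+1}$ up to level, with coordinates $(\tau',b,y)$ or $(\tau',b)$.

The components of $\overline T\cap\Sigma$ have dimension at least $\dim T-2$. By (4.3) they contain points with $\tau'$ Hodge generic and with any prescribed rational real coordinates in an open set. These points cannot all satisfy one of finitely many non-trivial linear relations. So some component $T'$ is Hodge generic.

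*Case a).* Divide $f$ and $(\partial_w-2\pi ip_0)f$ by their leading exponentials and pass to the limit. Along $T'$, the series $f^{(p_0)}$ has multiplicity $\ge3$ at $y+p_0b$, and $f^{(p_1)}$ is singular at $y+p_1b$. Let $T''\subset\mathcal X_{g-1}$ be the image of $T'$ under $y+p_0b$. It is of type a).

*Case b).* Let $p_1$ be the least $p>0$ with $f^{(p)}\ne0$. Since $f$ is even, the terms $\pm p_1$ contribute equally to each second derivative at $z=0$. The equations $\partial_w^2f=\partial_w\partial_yf=0$ show that $f^{(p_1)}$ is singular at $p_1b$. The equations $f=\partial_y^2f=0$ give one of two conclusions:

- If $f^{(0)}\ne0$, then this even series has multiplicity $\ge3$ at $0$. We let $T''$ be the zero section over the image of $T'$.
- If $f^{(0)}=0$, then $f^{(p_1)}$ has multiplicity $\ge3$ at $p_1b$. We let $T''$ be the image of $T'$ under $p_1b$.

In all cases let $M''\subset\mathcal A_{g-1}$ be the image of $T''$. Let $\kappa$ be the largest dimension of the singular loci of the one or two series just used, at a general point of $M''$. The general fibres of $T'\to T''$ and $T''\to M''$ have dimension at most $\kappa$. Using (3.3) for the second inequality, we get

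$$\operatorname{def}T\ge\operatorname{def}T''+g-2-\kappa,\qquad\operatorname{def}T''\ge\binom{\kappa+2}{2}-\kappa\ge\frac{\kappa^2}{2}.$$

By induction $\operatorname{def}T''\ge d_{g-1}\ge\frac12$. Since $x-\sqrt{2x}$ increases for $x\ge\frac12$, we conclude that

$$\operatorname{def}T\ge d_{g-1}-\frac{g-6}{\sqrt3}+g-2\ge d_g.$$

This is a contradiction. $\square$

**(5.2) Corollary.** *Let $g\ge7$, and let $F_1,\dots,F_R$ be linearly independent even theta series that vanish at $z=0$ along a Hodge generic $M\subset\mathcal A_g$ of codimension $\chi$.*

*i) If their Hessians at $0$ are linearly dependent along $M$, then $\chi+R-1\ge d_g$.*

*ii) In any case $\chi\ge\min(R,d_g/2)$.*

*Proof.* For i), the linear relations between the Hessians form a closed subset of $M\times\mathbb P^{R-1}$. Take a subvariety of it that is generically finite over $M$. Its fibre over $\mathbb P^{R-1}$ through a very general point gives a Hodge generic subvariety of codimension at most $R-1$ in $M$. Along this subvariety a fixed non-zero combination of the $F_i$ has multiplicity $\ge3$ at $0$. Now apply (5.1).

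For ii), suppose $R>\chi$. By (1), any $\chi+1$ of the Hessians are dependent, so i) gives $2\chi\ge d_g$. $\square$

**(5.3) Corollary.** *Let $f\ne0$ have genus $g\ge7$ and level $\ell$. Let $\tau$ be a very general point of a Hodge generic $M\subset\mathcal A_g$ of codimension $\chi$, and let $y_1,\dots,y_n\in\mathbb C^g$, where $\chi+ng<d_g/2$.*

*Let $x_1,\dots,x_R$ be zeros of $f(\tau,\cdot)$ in $\bigcup_j(y_j+\mathbb Q\Lambda_\tau)$ such that the $2R$ points $\pm x_i$ are distinct modulo $\ell^{-1}\Lambda_\tau$. Then $R\le\chi+ng$.*

*Proof.* Say that $y_1,\dots,y_{n_0}$ form a maximal subset that is $\mathbb Q$-independent modulo $\mathbb Q\Lambda_\tau$. Express the $x_i$ as rational combinations of these and of the periods. The equations $f(x_i)=0$ then define a closed subset of $\mathcal X_g^{n_0}$ over $M$.

A component $Y$ through the given point is Hodge generic. Only countably many such $Y$ can occur and $\tau$ is very general, so $Y$ dominates $M$. Hence $\operatorname{codim}Y\le\chi+ng$.

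Apply (4.3) with $r=0$, choosing the torsion points so that the $\pm x_i$ stay distinct. The even parts of the $f[x_i]$ are independent by (3.1). They vanish at $0$ along a Hodge generic subvariety of codimension at most $\chi+ng$. Now use (5.2). $\square$

## 6. A Result on Lattices

The function $\varphi$ in (4.3) decides which terms of a theta series dominate in the limit. We shall use the one constructed here.

**(6.1) Proposition.** *There is a $\delta>0$ such that for all large $r$, with $s=\lfloor\delta r\rfloor$, there exist a function $\varphi$ on $\mathbb Z^r$ as in (4.3) and finite sets $\mathcal M_1,\mathcal M_2\subset\mathbb Z^r$ with the following properties.*

*a) $|\mathcal M_1|=r+s$, $\varphi=1$ on $\mathcal M_1$, and $\varphi>1$ outside $\mathcal M_1\cup\{0\}$.*

*b) For each $m\in\mathcal M_2$ there is a quadratic form $P_m$ such that $m$ is the unique minimum of $\varphi$ on $\mathbb Z^r\cap\{P_m\ne0\}$.*

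*c) Every subset of $\mathcal M_1$ with at most $r-s/16$ elements is linearly independent.*

*d) A non-zero linear form that is constant on at least $r-s/8$ elements of $\mathcal M_1$ takes at least $s^2/10$ values on $\mathcal M_2$.*

*Proof.* We construct a random lattice $L\subset\mathbb Q^r$ and identify it with $\mathbb Z^r$ at the end. Take a prime $p$ between $r^{11}$ and $2r^{11}$, and put

$$Q_1=\lfloor(1-r^{-1/4})\,p\sqrt{3/r}\rfloor,\qquad Q_2=\lfloor 3p/(2\sqrt r)\rfloor.$$

Both exceed $r^{10}$. Choose $v_1,\dots,v_{2s}\in p^{-1}\mathbb Z^r$ independently, as follows.

- For $j\le s$, the first $r-4$ coordinates of $pv_j$ are independent and uniform in $[-Q_1,Q_1]$. The last four are chosen by the four squares theorem so that $|v_j|=1$, or are zero if this is impossible.
- For $j>s$, all coordinates of $pv_j$ are independent and uniform in $[-Q_2,Q_2]$.

Let $e_1,\dots,e_r$ be the standard basis and put

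$$L=\mathbb Z^r+\sum_{j\le s}\mathbb Zv_j+\sum_{i,j>s}\mathbb Z(v_i-v_j).$$

We show that each of the following four statements holds with probability tending to $1$.

**1)** *We have $|v_j|^2=1$ for $j\le s$ and $|v_j|^2=\frac34+o(1)$ for $j>s$. All inner products between distinct vectors among the $e_i$ and $v_j$ are $o(1)$.*

This follows from Hoeffding's inequality.

**2)** *Any set of at most $r-s/16$ of the vectors $e_i,v_j$ is independent.*

A vector $v_j$ lies in a given subspace of codimension $\ge s/16$ with probability at most $r^{-10(s/16-4)}$. There are at most $4^r$ sets to consider.

**3)** *If a non-zero linear form is constant on a set of at least $r-s/8$ of the vectors $\pm e_i,\pm v_j$ ($j\le s$), no two of them opposite, then it annihilates fewer than $s/2$ independent vectors of the form $v_a-v_b-v_c+v_d$ with $a,b,c,d>s$.*

Fix $v_1,\dots,v_s$ satisfying 2), the set in question, and $\lceil s/2\rceil$ formally independent combinations. The linear forms that are constant on the set make up a space of dimension at most $s/8+1$.

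After row reduction, each combination contains a vector $v_a$ that occurs in no other. Impose the combinations one at a time. As long as the remaining space of forms is non-zero, a combination fails to reduce its dimension with probability at most $r^{-10}$.

So a non-zero form survives with probability at most $2^sr^{-15s/4}$. The number of choices is at most $9^rr^{2s+4}$, which proves 3).

**4)** *The only vectors of $L$ with $|m|^2\le7/4$ are $0$, the $\pm e_i$, the $\pm v_j$ with $j\le s$, and the $v_i-v_j$ with $i,j>s$.*

Let $c\in(\mathbb Z/p)^{2s}$. Modulo $1$, the first $r-4$ coordinates of $\sum c_jv_j$ are independent copies of a variable $Y=\sum c_jU_j/p$, with each $U_j$ uniform in an interval. Let $\psi(c)$ be the probability that $Y$ lies within $4/\sqrt r$ of an integer.

Call $c$ *short* if $\sum c_jv_j+\mathbb Z^r$ contains a vector with $|m|^2\le2$. Such a vector has at most $r/8$ coordinates exceeding $4/\sqrt r$ in absolute value. So $c$ is short with probability at most $2^r\psi(c)^{r/2}$. If $\psi(c)\le3/4$, Hoeffding's inequality also bounds this probability by $e^{-r/50}$.

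Let $H_j\le\sqrt p$ be the least sup-norm of a non-zero vector in the plane lattice $\{(a,b):b\equiv ac_j\bmod p\}$, and let $H=\max H_j$. At most $(6H^2)^{2s}$ vectors $c$ have a given value of $H$.

Put $Q=p/\sqrt r$. A coset of the plane lattice has $O(Q^2/p+Q/H_j)$ points in a square of side $O(Q)$. Conditioning on all but one of the $U_j$, and using $H\le r^6$, we get

$$\psi(c)=O(r^{-1/2}+H^{-1})=O(H^{-1/12}).$$

Take $\delta\le1/200$. For a large absolute constant $H_0$, the probability that some $c$ with $H>H_0$ is short then tends to $0$.

After shrinking $\delta$, there are at most $e^{r/100}$ vectors $c$ with $H\le H_0$. For these we have $\psi(c)\le3/4$ in each of the following two cases.

- Some $c_j$ is congruent to a reduced fraction $b/a$ with $2\le a\le H_0$ and $|b|\le H_0$. Then $c_jU_j/p=kU_j/a+O(r^{-1/2})$ with $k$ prime to $a$. Given the other variables, at most one class of $U_j$ modulo $a$ brings $Y$ close to an integer.
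- All $c_j$ are integers bounded by $H_0$, and at least $T_0$ of them are non-zero, where $T_0$ is a large constant. The sum of $T_0$ such terms is $O(r^{-1/2})$. By the Kolmogorov–Rogozin inequality it lies in a given interval of length $8/\sqrt r$ with probability $O(T_0^{-1/2})$.

Hence every short $c$ is represented by an integer vector of bounded length. For such $c$ and a vector $m=x+\sum c_jv_j$ of bounded length, statement 1) gives

$$|m|^2=|x|^2+\sum_{j\le s}c_j^2+\tfrac34\sum_{j>s}c_j^2+o(1).$$

For the classes that make up $L$ we have $\sum_{j>s}c_j\equiv0\pmod p$, so this sum is $0$. This proves 4).

Now fix a choice satisfying 1)–4). Let $l$ be a rational linear form that vanishes on none of the non-zero vectors in 4). Let $\mathcal M_1$ consist of those $\pm e_i$ and $\pm v_j$ ($j\le s$) on which $l>0$. Let $\mathcal M_2$ consist of those $v_i-v_j$ ($i,j>s$) on which $l>0$. Then c) holds by 2).

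The set $\mathcal M_2$ spans a space $U$ of dimension $s-1$, and its squares form a basis of $\operatorname{Sym}^2U$. By 2), each element of $\mathcal M_1$ is separated from the others by a product of two linear forms vanishing on $U$. So $\mathcal M_1\cup\mathcal M_2$ imposes independent conditions on quadratic forms.

Take a rational quadratic form $q$ that agrees with $l$ on $\mathcal M_1$. For a small rational $\eta>0$ put

$$\varphi(m)=|m|^2+\eta\,(q(m)-l(m)).$$

Then a) holds. So does b), if we take for $P_m$ a form that is non-zero at $m$ and vanishes on the rest of $\mathcal M_1\cup\mathcal M_2$.

Finally let $\nu$ be a form as in d). Let $K\subset U$ be spanned by the differences of elements of $\mathcal M_2$ on which $\nu$ has the same value. By 3) we have $\dim K<s/2$. The image of $\mathcal M_2$ in $U/K$ has as many elements as $\nu$ has values, and its squares span $\operatorname{Sym}^2(U/K)$. This proves d). $\square$

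## 7. Proof of the Quadratic Bound

**(7.1) Theorem.** *There is an $\epsilon_0>0$ with the following property. Let $f\ne0$ be a theta series of genus $g$ and depth $\le\epsilon_0g$. If $\dim\operatorname{Sing}f(\tau,\cdot)\ge1$ along a Hodge generic $N\subset\mathcal A_g$, then $\operatorname{codim}N\ge\epsilon_0g^2$.*

*Proof.* By (3.3) we may assume that $g$ is large. Put

$$h=\lfloor\delta g/200\rfloor,\qquad r=g-h,\qquad s=\lfloor\delta r\rfloor\ge100h,\qquad n=\lfloor h^2/(100g)\rfloor.$$

We may assume that $f$ has depth $\le h$. Since $nh$ is of order $g^2$, it suffices to derive a contradiction from $c=\operatorname{codim}N\le nh$.

**Step i) The degeneration.** Fix $\ell$ so that $f$ lives on $\mathcal X_g$. Choose a subvariety $\mathcal Z\subset\mathcal X_g$ of singular points that dominates $N$ and whose general fibre $Z$ is a curve.

Let $Y$ be a component of the $n$-fold fibre power of $\mathcal Z$ that dominates $N$. It is Hodge generic in $\mathcal X_g^n$, of codimension

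$$\chi=c+n(g-1)\le h^2/50.$$

Let $Y^\circ$ be its part over a dense open subset of $N$ on which the fibres $Z$ are curves of constant degree whose Hessians lie in the conormal space of $N$.

Apply (4.3) with the function $\varphi$ of (6.1). We choose the rational point of $\mathcal U$ as follows.

- The entries of $\alpha,\beta$ lie in $p^{-1}\mathbb Z$, for a large prime $p>\ell\deg Z$.
- The map $m\mapsto bm$ sends $\mathbb Z^r$ onto $p^{-1}\Lambda_{\tau'}/\Lambda_{\tau'}$. Its kernel contains no non-zero sum of at most four elements of $\pm(\mathcal M_1\cup\mathcal M_2)$.
- The points $y_1,\dots,y_n$ are distinct modulo $\ell^{-1}\Lambda_{\tau'}$.

This is possible because the second condition excludes a proportion of the matrices that tends to $0$ as $p\to\infty$. We obtain a Hodge generic $M\subset\mathcal A_h$ of codimension $\chi$. Fix a very general $\tau_0'\in\tilde M$.

By the assumption on the depth, there is a theta series $f'\ne0$ of genus $h$ and level $\ell$ with

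$$f=\sum_{m\in\mathbb Z^r}e(\tfrac12m^tt^*m+m^tw^*)\,f_m(\tau',y),\tag{3}$$

where $f_m$ equals $f'[\alpha m,\beta m]$ up to a root of unity.

**Step ii) Counting zeros.** For $x\in\mathbb C^h$ and $i=1,2$ put

$$E_i(x)=\{m\in\mathcal M_i:\ f'(\tau_0',x+bm)=0\}.$$

In this step points are compared modulo $\ell^{-1}\Lambda_{\tau_0'}$. Let $x_1,\dots,x_{n'}$ be distinct points, with $n'\le h/20$. Then $\chi+n'h\le0.07h^2<d_h/2$, so (5.3) applies.

Any four elements of $\mathcal M_1$ are independent. So for given $i$ and $j$, at most three $m\in\mathcal M_1$ occur in a non-trivial coincidence $x_i+bm=\pm(x_j+bm')$ with $m'\in\mathcal M_1$. Discarding these, we get

$$\sum_{i=1}^{n'}\bigl(|E_1(x_i)|-3n'\bigr)\le\chi+n'h.\tag{4}$$

For a single $x$, the points $x+bm$ with $m\in\mathcal M_2$ are distinct, and at most one of them equals its negative. So (5.3) also gives

$$|E_2(x)|\le2(\chi+h)+1\le h^2.\tag{5}$$

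**Step iii) The limit curves.** Along the branch that reaches $\tau_0'$, the abelian varieties degenerate to an extension $G$ of $X'=\mathbb C^h/\ell\Lambda_{\tau_0'}$ by $\mathbb G_m^r$. The function $u_m=e(m^tw^*/\ell)$ is a nowhere vanishing section on $G$ of the pull-back of a flat line bundle $\mathcal P_m$ on $X'$. By the choice of $b$, the $\mathcal P_m$ fill the $p$-torsion of $\operatorname{Pic}^0(X')$.

Fix $j$ and translate $Z$ so that its $j$-th marked point is the origin. In the semi-abelian model, the limit of these curves has a one-dimensional component $Z_j\subset G$ through the origin. Let $C_j$ be its smooth complete model. The terms of (3), suitably rescaled, converge on $Z_j$ to

$$T_m=\kappa_m\,u_m^\ell\,f_m(\tau_0',y_j+y),\qquad\kappa_m\in\mathbb C^*.$$

These are rational sections of a single line bundle on $C_j$.

By (6.1a), the limit of the equations $\partial f/\partial w^*=0$ is

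$$\sum_{m\in\mathcal M_1}m\,T_m=0.\tag{6}$$

By (6.1b), each $T_m$ with $m\in\mathcal M_2$ is the limit of a multiple of $P_m(\partial/\partial w^*)f$. The second derivatives of $f$ span a space of dimension at most $c$ on $Z$. Passing to the limit in the minors that express this, we find

$$\dim\langle T_m:\ m\in\mathcal M_2\rangle\le c.\tag{7}$$

**Step iv) The ends.** An *end* is a point of $C_j$ that does not map to $G$. At an end, $\nu(m)=\operatorname{ord}u_m^\ell$ is a non-zero linear form. Let $x\in\mathbb C^h$ represent the value of $y_j+y$ there. Then $\operatorname{ord}T_m=\nu(m)$ for $m\in\mathcal M_i\setminus E_i(x)$.

Sections of different orders are independent. So by (5) and (7), the form $\nu$ takes at most $c+h^2<s^2/10$ values on $\mathcal M_2$. By (6.1d), each of its level sets in $\mathcal M_1$ has fewer than $r-s/8$ elements.

Suppose that the $T_m$ with $m\in\mathcal M_1$ do not all vanish identically. By (6), the indices of those of minimal order are linearly dependent. By (6.1c) there are more than $r-s/16$ of them, and $\nu$ is constant on the ones outside $E_1(x)$. Hence

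$$|E_1(x)|\ge s/16.\tag{8}$$

If all these $T_m$ vanish identically, then (8) is trivial.

If $Z_j$ lies in the torus, we can say more. It has an end, and $T_m$ vanishes identically for $m\in E_1(y_j)$. So $\nu$ would be constant on all the indices of minimal order, which is impossible. Therefore $E_1(y_j)=\mathcal M_1$ in this case.

**Step v) Conclusion.** If every $Z_j$ lies in the torus, then (4), applied to $y_1,\dots,y_n$, gives

$$n(r+s-3n)\le\chi+nh\le n(r+3h).$$

This contradicts $s\ge100h$.

So some $C_j$ maps non-trivially to $X'$. The polarization form of the nearby abelian varieties is the sum of a positive form in $w^*$ and the polarization form in $y$. Comparing areas on compact subsets of $G$ shows that $C_j$ has degree at most $\deg Z$ with respect to the principal polarization of $X'$.

Since $\operatorname{End}(X')=\mathbb Z$, the composite $\operatorname{Pic}^0(X')\to\operatorname{Jac}(C_j)\to X'$ is $\mu$ times an isomorphism, with $0<\mu\le\deg Z<p$. The divisor of $u_m$ represents $\mathcal P_m$ and is supported on the ends. Thus the images of the ends generate a subgroup of $X'$ containing $X'[p]\cong(\mathbb Z/p)^{2h}$.

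As $p$ does not divide $\ell$, at least $2h$ of these images are distinct modulo $\ell^{-1}\Lambda_{\tau_0'}$. Apply (4) and (8) to $n'=\lfloor h/20\rfloor$ of the corresponding points $x$. We get

$$6n'h\le n'(s/16-3n')\le0.07h^2,$$

which is false for large $h$. $\square$

## 8. Non-simple Abelian Varieties

Let $A$ and $B$ be complementary abelian subvarieties of $(X,\Theta)$, of dimensions $\rho\le g'=g-\rho$. We allow $A=0$. We recall the following from [D1, §9] and [B-L, Ch. 12].

The restrictions $L_A$ and $L_B$ of $\Theta$ have types $(a_1,\dots,a_\rho)$ and $D=(1,\dots,1,a_1,\dots,a_\rho)$. Write $B=\mathbb C^{g'}/(\tau\mathbb Z^{g'}+D\mathbb Z^{g'})$. After a translation, the pull-back of $\Theta$ to $A\times B$ has the equation

$$\theta_a(\tau,z)=\sum_{\alpha\in D^{-1}\mathbb Z^{g'}/\mathbb Z^{g'}}s_\alpha(a)\,\theta[\alpha,0](\tau,z).$$

Here the $s_\alpha$ form a basis of $H^0(L_A)$ that does not depend on $\tau$. Conversely, any two polarized abelian varieties of these types can be glued in this way, and the results fill loci of codimension $\rho g'$ in $\mathcal A_g$.

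Each $\theta_a$ is a theta series of depth $\le\rho$. It is zero exactly when $a$ is a base point of $L_A$. In that case $\operatorname{Sing}(\Theta)$ is cut out on $a+B$ by $\rho$ sections of $L_B$, so

$$\dim\operatorname{Sing}(\Theta)\ge g-2\rho.\tag{9}$$

**(8.1) Lemma.** *Let $N\subset\mathcal A_g$ be a subvariety of codimension $c<g^2/4$. Its very general member has a decomposition as above, with $\rho<g/2$ and $B$ Hodge generic. The deformations in $N$ that keep $A$ fixed give a Hodge generic $M\subset\mathcal A_{g'}$ of codimension at most $c-\rho g'$.*

*Proof.* If the simple factors have dimensions $g_i$, then $c\ge(g^2-\sum g_i^2)/2$. So one factor $B$ has dimension $g'>g/2$. Fixing $A$ gives a subvariety $M$ with

$$\operatorname{codim}M\le c-\rho g'<g'^2/4.$$

It remains to show that if a simple $B$ has Hodge group $G\neq\mathrm{Sp}_{2g'}$, then its Mumford–Tate domain has dimension at most $g'(g'+2)/4$.

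If $\operatorname{End}(B)\ne\mathbb Z$, then $B$ has multiplication by a totally real field of degree $e\ge2$ or by an imaginary quadratic field. The dimension is then at most $g'(g'+e)/(2e)$ or $g'^2/4$ respectively [B-L, Ch. 9].

Otherwise $H_1(B,\mathbb C)$ is a tensor product of irreducible representations of the simple factors of $G_{\mathbb C}$. The Hodge cocharacter has only two weights, so it acts non-trivially on just one of them. If there are several factors, this representation has dimension at most $g'$, and the domain has dimension at most $g'^2/4$.

If $G_{\mathbb C}$ is simple, the domain has dimension at most $\frac12\dim G$. By the table in [A-V-E], either $\dim G\le2g'$, or the pair $(\dim G,2g')$ is one of

$$(21,14),\ (35,20),\ (55,32),\ (66,32),\ (78,64),\ (133,56).$$

The bound holds in each case. $\square$

**(8.2) Lemma.** *Fix $A$ and let $B$ vary in a Hodge generic $M\subset\mathcal A_{g'}$ of codimension $\chi$. Suppose that $\operatorname{Sing}(\Theta)$ has a component of dimension $k\ge\rho$ that does not lie over the base locus of $L_A$. Then $\chi\ge\binom{k-\rho+2}{2}$. If $k>\rho$, then also $\chi+\rho g'\ge\epsilon_0g'^2$.*

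*Proof.* Let $S\subset A\times\mathcal X_{g'}$ be the corresponding family. Take the fibre of $S\to A$ through a very general point, lying over $a\in A$. Its image in $M$ is Hodge generic, of some codimension $e\le\rho$ in $M$. Along this image the series $\theta_a\ne0$ is singular in dimension at least $k-\rho+e$.

By (3.3) we get $\chi+e\ge\binom{k-\rho+e+2}{2}$, which implies the first assertion. The second is trivial if $\rho>\epsilon_0g'$, and otherwise it follows from (7.1). $\square$

We put $\epsilon=\min(\epsilon_0,1)/4$.

*Proof of Theorem (2.1).* Either $\operatorname{codim}N\ge g^2/4$, or $N$ is Hodge generic by (8.1). In the latter case apply (7.1) to $\theta$. $\square$

*Proof of Theorem (2.2).* Let $N$ be a component of $N_{g,k}$ whose codimension $c$ is less than both $k(g-k)$ and $(g^2-k^2)/4$. Apply (8.1). Since $\rho(g-\rho)\le c$, we have $\rho<k$ and $g-2\rho>k$. So $L_A$ is base point free by (9).

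Now (8.2) gives $c\ge\epsilon g^2$ and

$$c\ge\rho g'+\binom{k-\rho+2}{2}\ge\binom{k+2}{2},$$

where the last step uses $g'\ge k+1$. $\square$

*Proof of Theorem (2.3), part i).* We take $C$ large enough for the inequalities below.

**The lower bound.** Suppose that a component of $N_{g,k}$ has codimension less than $k(g-k)+2^k$. Apply (8.1). Then $\rho\le k$, and $L_A$ is base point free by (9). By (8.2) we must have $\rho=k$, so $\chi=\operatorname{codim}M<2^k$.

Let $S\subset A\times\mathcal X_{g'}$ be a family of $k$-dimensional components of the singular locus, dominating $M$. Since the derivatives in $a$ also vanish on $S$, formula (1) applies to the Hessians of the $\theta_a$.

Suppose first that the fibres of $S$ have positive-dimensional image in $B$. Over a generically finite cover of $M$, choose $\chi+1$ points $(a_j,y_j)$ of $S$ with the $y_j$ linearly independent. Their Hessians are dependent.

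Fix the $a_j$, and then make the $y_j$ torsion by (4.3), in such a way that (3.1) applies. This gives a Hodge generic subvariety of $\mathcal A_{g'}$ of codimension at most $\chi+(\chi+1)g$. On it the even parts of the $\theta_{a_j}[y_j]$ contradict (5.2i), because $2\chi+(\chi+1)g<d_{g'}$.

Hence $S=A\times T$ for a subvariety $T\subset\mathcal X_{g'}$ of codimension $\chi+g'$. All members of $V=H^0(L_B)$ are singular along $T$, and $\dim V\ge2$.

Suppose that $T$ is Hodge generic. Apply (4.3) with

$$h=\lfloor g'/4\rfloor,\qquad r=g'-h,\qquad\varphi(m)=\sum_i(m_i^2-m_i/2).$$

For $f\in V$, expand as in (3). The limit of $\partial f/\partial w_i^*=0$ is $f'(\tau',y+be_i)=0$, for $i=1,\dots,r$. For general rational coordinates, (3.1) gives $2r$ independent even series that vanish at $0$ on a Hodge generic subvariety of codimension $\chi+g'$. Since $\chi+g'<2r<d_h/2$, this contradicts (5.2ii).

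So $T$ is a torsion section $y$. For $f\in V$ the odd part of $f[y]$ has multiplicity $\ge3$ at $0$ along $M$, hence is zero by (3.3ii). Thus all the $f[y]$ are even, and (5.2ii) gives $\dim V\le\chi<2^k$.

For $x\in K(L_B)$ the operator $[x]$ preserves this space of even series, so it agrees with $[-x]$ on it. The commutator pairing on $K(L_B)$ is non-degenerate, so $2K(L_B)=0$. Hence all $a_i\le2$, and $a_1=1$ because $\prod a_i=\dim V<2^k$.

Up to translation, $H^0(L_A)$ is then spanned by functions $\theta[\alpha,0]$ with $\alpha\in\{0\}\times\frac12\mathbb Z^{k-1}$. At the half period with characteristic $(e_1/2,e_1/2)$ they all become odd theta constants and vanish. This contradicts base point freeness.

**The upper bound.** Take $\rho=k$ and $L_A$ of type $(2,\dots,2)$. The $2^k$ series $\theta[\alpha,0]$ that span $H^0(L_B)$ are even. Their values at $0$ are modular forms, and the boundary of the Satake compactification has codimension $g'>2^k$. So they all vanish on some $M\subset\mathcal A_{g'}$ of codimension at most $2^k$.

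This $M$ is Hodge generic by (8.1). Along it $A\subset\operatorname{Sing}(\Theta)$, and by (8.2) the general member has no singular component of larger dimension. Letting $A$ vary, we obtain a subvariety of $N_{g,k}$ of codimension at most $k(g-k)+2^k$. $\square$

*Proof of Theorem (2.3), part ii).* The hypotheses imply $g\le3k$ and $\binom{k+2}{2}\ge(g^2-k^2)/4$. So the lower bound follows from (2.2).

For the upper bound we use Debarre's families [D1]. Put $\rho=(g-k)/2\le k$, and take $A$ and $B$ general of type $(1,\dots,1,\rho)$.

In dimension $d\ge\rho$, the base scheme of a general polarization of this type has codimension $\rho$, and it is reduced if $d=\rho$. It suffices to check this on one example, cf. [D-H-S]. Take $d$ elliptic curves, each with a line bundle of degree $\rho$ and its standard basis $t_\alpha^{(i)}$, $\alpha\in\mathbb Z/\rho$. For fixed $i$ these sections have simple and disjoint zeros. The products $\prod_it_\alpha^{(i)}$ descend to a basis of sections of a polarization of the required type on a quotient of the product, and the claim is evident for them.

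It follows that over each of the finitely many base points of $L_A$, the singular locus of $\Theta$ is the base locus of $L_B$. This has dimension $g'-\rho=k$. By (8.2) with $\chi=0$, all other components have dimension less than $\rho$. So this family lies in $N_{g,k}$, and its codimension is $\rho g'=(g^2-k^2)/4$. $\square$
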